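\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}

\begin{document}

\title[The realization of Jones polynomials]{Decompositions of link diagrams and the realization of Jones polynomials}
\author{Claude}
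\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Laurent polynomials are Jones polynomials of knots. The classical evaluations at roots of unity have to be supplemented by divisibility conditions on the Taylor coefficients at $t=-1$ and by one sporadic congruence, and nothing else is required. The knots are built by substituting tangles into templates, as in a 2-decomposition of a ribbon graph.
\end{abstract}


\maketitle

\section{Introduction}

This paper is about the range of the Jones polynomial. Suppose that a link diagram is assembled by placing tangles in the holes of a template. Its Kauffman bracket is then multilinear in the brackets of the tangles. When each tangle has four ends, the corresponding structure on ribbon graphs is a 2-decomposition in the sense of Huggett and Moffatt~\cite{HM}. They extended Brylawski's tensor product formula~\cite{Br} to the Bollob\'as--Riordan polynomial of a 2-decomposition, and used the connection with the Jones polynomial~\cite{DFKLS} to study mutation. Such formulae compute a polynomial from given pieces. We take up the inverse question, and ask which polynomials can be produced by choosing the pieces.

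For the Alexander polynomial the answer is due to Seifert~\cite{Se}. For the Jones polynomial the question was posed by Jones~\cite{Jo2}; see also~\cite[Section 1.1]{Oh}. Put $\zeta=e^{\pi i/3}$, and expand $f\in\Z[t^{\pm1}]$ as $f=\sum_{j\ge0}f_j(t+1)^j$. It is classical~\cite{Jo1,LM} that the Jones polynomial of a knot satisfies
\begin{itemize}
\item[(A1)] $f(1)=1$, $f'(1)=0$, $f(\zeta^2)=1$ and $f(i)=\pm1$;
\item[(A2)] $f(\zeta)=\pm(\sqrt{-3})^{d}$ for some $d\ge0$, and $3^d$ divides $f_0$.
\end{itemize}
Kanenobu, Kishimoto and Sumi~\cite{KKS} used these evaluations to list the candidates of small span. The closest constructive results that we know produce coincidences and congruences among Jones polynomials~\cite{Ka,EKT,EF}.

We find two further conditions:
\begin{itemize}
\item[(A3)] $3^{\,d+1-2j}$ divides $f_j$ for $1\le j\le d/2$;
\item[(A4)] if $d=4$, then $f_2\,f(\zeta)\not\equiv27\pmod{81}$.
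\end{itemize}
Our main result, Theorem~\ref{th:main}, is that \emph{$f$ is the Jones polynomial of a knot if and only if it satisfies} (A1)--(A4).

\medskip

The proof has a local part and a global part. Near $t=-1$ the Jones polynomial is a perturbed determinant, whose leading terms are integrals over a Grassmann algebra. This description comes from the physics literature~\cite{KS,RS}. We use it both to derive (A3) and (A4) and to show that there are no other local restrictions. Related earlier work includes Mullins' expression of $f_1$ through the Casson--Walker invariant~\cite{Mu}, Eisermann's study of the order of vanishing at $-1$~\cite{Ei}, and the disproof of the 3-move conjecture~\cite{DP}.

The global part removes the error that remains. The difficulty is that substitution multiplies polynomials, whereas we need to add them. We construct a template which adds two quantities, at the price of a fixed factor. A tree of depth $m$ then adds $2^m$ quantities at the price of the $m$-th power of this factor, and Wiener's lemma shows that $e^{o(m)}$ summands are enough to cancel that power. The templates are made from commutators, in the manner of Stanford's Brunnian braids~\cite{St} and Bennett's reversible computation~\cite{Be}.

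The paper is arranged as follows. Section~\ref{s:pre} sets up the calculus of tangles. Section~\ref{s:nec} gives the expansion at $t=-1$ and proves that the conditions are necessary. Sections~\ref{s:loc} and~\ref{s:glob} contain the local and the global constructions. In Section~\ref{s:knots} we apply them to knots.

\section{Preliminaries}\label{s:pre}

\subsection{Tangles and 2-decompositions}

We use the Kauffman bracket and standard recoupling theory~\cite{KL}. Put $t=A^{-4}$, $R=\Z[t^{\pm1}]$, and
\[
s=-t,\quad h=1+t,\quad \kappa=t-1,\quad \Phi_3=t^2+t+1,\quad\Phi_4=t^2+1,\quad\Phi=t^2-t+1,\quad c=\kappa h\Phi_3\Phi_4\Phi .
\]
A loop has value $\delta=-A^2-A^{-2}$. If $Q=\delta^2$, then $Q-1$, $Q-2$ and $Q-3$ equal $\Phi_3/t$, $\Phi_4/t$ and $\Phi/t$.

Let $S_n$ be the module spanned by the crossingless matchings of $2n$ points. A vector is \emph{realizable} if it is the bracket of a tangle, up to a factor $\pm A^k$. Gluing preserves realizability. Brackets are homogeneous for a $\Z/4$-grading, so all coefficients lie in $R$ once the crossingless diagrams have been multiplied by suitable powers of $A$. We make these normalizations without comment.

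For a link $L$, let $V(L)\in R$ be its bracket divided by $\delta$, defined up to $\pm t^k$. If it can be normalized so that $V(1)=1$ and $V'(1)=0$, then $L$ is a knot and $V$ is its Jones polynomial $V_L$. So we need not keep track of framings or of components.

A \emph{band} is a pair of adjacent strands. To \emph{cut} it is to insert a cap and a cup. Let $\ep$ be $-A^{-2}$ times this diagram, so that $\ep^2=h\ep$. A crossing is $\sigma=1-\ep$, and $P=1-\ep/h$ is the Jones--Wenzl idempotent. We write
\[
(\la_0,\la_1)=\la_0\,\ep/h+\la_1P .
\]
For the tangle of a plane graph, these coordinates are proportional to $(f_e+g_e,g_e)$ in the notation of~\cite[Theorem 1]{HM}. Define
\[
Y=\{y\in R:(1,y)\text{ is realizable}\},\qquad \cX=\{y-1:y\in Y\}.
\]
Then $Y$ is closed under products, $s^{\pm1}\in Y$, and $\cX\subseteq hR$.

On the spin $J$ part of a bundle of strands, a full twist acts by $t^{\pm J(J+1)}$ up to a common unit, and a meridian acts by $-(t^{J+1/2}+t^{-J-1/2})$.

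\subsection{Triples and hooks}

A \emph{triple} is a realizable vector in $S_3$. The pairs of points $(1,2)$, $(3,4)$ and $(5,6)$ are its \emph{ports} 1, 2 and 3. As in the Potts model, we regard a triple as a function of a $Q$-colouring of the three regions between the ports, with $Q$ treated as a variable. Three cups give the indicator function of the constant colourings. Let $E$ be the value when only the two regions beside port 3 agree, and $B$ the value when all three differ. After $P$ has been applied to ports 1 and 2 only $E$ and $B$ remain, and after it has been applied to all three ports only $B$ remains.

A triple is a \emph{hook} if capping port 1 leaves cups at ports 2 and 3. It is \emph{normal} if capping the points $2,3$ gives the same result as it does for three cups.

Take a band joining ports 1 and 2, with a cup at port 3 beside it, and put $n$ full twists in the band together with one strand of the cup. This is a hook with
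\begin{equation}\label{eq:hook}
B=\frac{1-\la}{Q-1},\qquad E=\la+B,\qquad \la=t^{3n}.
\end{equation}
The \emph{plain hook} has $n=1$, $E=t\Phi$ and $B=-t\kappa$. Inserting $(1,y)$ in port 3 of a hook gives a hook with $B$ multiplied by $y$. If we do this to \eqref{eq:hook} and then sum over the colour between ports 2 and 3, we find that
\begin{equation}\label{eq:amp}
x\in\cX\ \Longrightarrow\ (1-t^{3n})\,\nu x\in\cX,\qquad\text{where }\nu=\frac{Q-2}{Q-1}.
\end{equation}
The multipliers for $n=1,2$ are $\rho_1=-\kappa\Phi_4=1-t\Phi$ and $\rho_2=-\kappa h\Phi_4\Phi$.

\begin{lemma}\label{l:affine}
Let $M$ be odd and $N\ge1$. Every element of $\Phi R$ is congruent modulo $(M,h)^N$ to some $g$ with $1+hg\in Y$.
\end{lemma}

\begin{proof}
The set of such $g$ contains $0$ and is preserved by $g\mapsto sg-1$ and $g\mapsto\rho_1g$. These maps permute the finite ring $R/(M,h)^N$, so they generate a group. Their commutator is translation by a unit times $1-\rho_1=t\Phi$. Conjugation by the first map multiplies translations by $s$.
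\end{proof}

\subsection{Admissible polynomials}

\begin{definition}
A Laurent polynomial is \emph{admissible} if it satisfies (A1)--(A4).
\end{definition}

Let $\cO=\Z_3[[h]]$, with maximal ideal $\m=(3,h)=(\Phi,h)$. Give $3$ weight one and $h$ weight two, so that $\Phi=3-3h+h^2$ has weight one. We say that $f\in\cO$ has property $(D_d)$ if $3^d\mid f_0$ and $f-f_0$ has weight at least $d+1$. This is (A3) together with the second half of (A2). If $f$ has $(D_{d-1})$ then $\Phi f$ has $(D_d)$.

For a link $L$, let $d(L)$ be the dimension of the first homology of its double branched cover over $\F_3$. Then $V(L)(\zeta)$ is a unit times $(\sqrt{-3})^{d(L)}$ by~\cite{LM}, and cutting a band changes $d(L)$ by at most one. Note that $h(\zeta)$ is a unit times $\sqrt{-3}$.

\section{The Jones polynomial near $t=-1$}\label{s:nec}

\subsection{An expansion for the Jones polynomial}

For $k=3,5$, let $\tau_k$ be the square of the full twist on $k$ strands, normalized to act by $t^{2(m^2-1)}$ on the part of spin $m-\frac12$. We call $\tau_3$, $\tau_5$ and their conjugates \emph{double twists}. If $\Pi_m$ is the projection to that part, then
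\[
\tau_k-1=(t^6-1)\Pi_2+(t^{16}-1)\Pi_3,
\]
with $\Pi_3=0$ for $k=3$. Both projections are defined over $\cO$. Indeed $\Pi_2$ is a polynomial in the full twist, whose eigenvalues are $1,-1,1$ modulo $\m$, and $\Pi_3$ is the Jones--Wenzl idempotent on five strands, whose denominators $[5]$ and $[5][4]/[2]$ are units. Any closure of $\Pi_3$ contributes a multiple of $[6]/[2]=t^{-2}\Phi_3\Phi$ to $V$. Hence \emph{inserting a double twist changes $V$ by a multiple of $\Phi h$}, and it preserves $d(L)$.

Let the braid group $B_n$ act on the exterior algebra of $R^n$, with basis indexed by subsets $I\subseteq\{1,\dots,n\}$. The generator $\sigma_i$ acts by the Burau matrix $\left(\begin{smallmatrix}1-t&t\\1&0\end{smallmatrix}\right)$ if $I$ contains exactly one of $i,i+1$, and trivially otherwise. This is the six-vertex model, and $V$ of the closure of $X$ is
\[
\operatorname{tr}X=\sum_{I\not\ni1}t^{|I|}X_{II}.
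\]
Let $H$ be the first homology of the double cover of the disc, with its basis $u_1,\dots,u_{n-1}$ of lifted arcs. At $t=-1$ each braid acts through the exterior powers of its Burau matrix, and $\ep_i=u_i^+u_i^-$. Here $u^+$ is an exterior multiplication and $u^-$ a contraction, both linear and equivariant in $u\in H$. For an arc $\al$ between punctures we write $\sigma_\al=1-\ep_\al$ for its half twist, and also write $\al$ for its class in $H$.

From now on treat the $u^\pm$ as anticommuting variables. For $a,b\in H$ put
\[
q_a=a^+a^-,\qquad (a,b)=q_{a+b}-q_a-q_b,\qquad [a,b]=(a^+b^-+a^-b^+,\ a^+b^+,\ a^-b^-),
\]
and use the product $X\cdot X'=X_0X'_0-2X_1X'_2-2X_2X'_1$ on such vectors. An \emph{invariant} is a polynomial in the $q_a$ over $\Z_3$, and a \emph{vertex} is an element $[a,b]\cdot[a',b']$. Direct expansion gives
\begin{gather}
[a,b]\cdot[a',b']=(a,a')(b,b')-(a,b')(b,a'),\notag\\
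[a,b]\cdot[a,b']=3q_a\,(b,b'),\qquad([a,b]\cdot X)([a,b]\cdot X')=2q_aq_b\,X\cdot X'.\label{eq:vertex}
\end{gather}
So a vertex is an invariant, it is alternating in its four arguments modulo 3 times invariants, and its square is $12q_aq_bq_{a'}q_{b'}$. To a double twist we attach $\Om=\sum[a_i,b_i]$, summed over a symplectic basis of the homology of its three or five strands, and we put $\Om^2=\Om\cdot\Om$.

\begin{lemma}\label{l:exp}
Let $\tau$ be a product of double twists with exponents $n_i$, let $\al_1,\dots,\al_r$ be arcs, and put $e=n-1-r\ge0$. Then $\operatorname{tr}(\tau\ep_{\al_1}\cdots\ep_{\al_r})$ is divisible by $h^{\lceil e/2\rceil}$. If $e=2k$, the coefficient of $h^k$ is
\[
\int\exp\Bigl(-2\sum n_i\Om_i^2\Bigr)\,q_{\al_1}\cdots q_{\al_r},
\]
where $\int$ is the coefficient of $q_{u_1}\cdots q_{u_{n-1}}$, with a sign depending only on $n$.
\end{lemma}

\begin{proof}
Let $F_j$ be spanned by products of at most $j$ factors, each a multiplication times a contraction. Then $[F_j,F_l]\subseteq F_{j+l-1}$, and the symbols lie in a Grassmann algebra. Each $\sigma_i^{\pm1}$ is $1+hX$ times its value at $t=-1$. Here $X\in F_2$ acts on two positions, so its symbol has square zero, and conjugation by the value at $t=-1$ preserves each $F_j$. It follows that $\ep_\al\in q_\al+\sum_{j\ge1}h^jF_{2j}$. It also follows that a braid which is trivial at $t=-1$ lies in $\sum h^jF_{2j}$, and that its symbol is the exponential of the term linear in $h$.

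For a double twist on $2g+1$ strands this term is $-2h(m^2-1)$. At $t=-1$, the representation of spin $m-\frac12$ is the primitive part of the exterior power of degree $g+1-m$ of the homology~\cite{EJ}. So $m^2-1$ is the Casimir operator of the Lefschetz $\mathfrak{sl}_2$, whose symbol is $\Om^2$.

Finally, $t^{|I|}=(-1)^{|I|}(1-h)^{|I|}$. For $X\in F_j$, the entry $X_{II}$ is a polynomial of degree at most $j$ in the indicator of $I$. Its alternating sum therefore vanishes if $j<n-1$, and depends only on the symbol if $j=n-1$. The coefficient of $h^j$ in $(1-h)^{|I|}$ has degree only $j$, so this factor does not affect the leading term. The normalization follows from $\operatorname{tr}(\ep_1\cdots\ep_{n-1})=\pm1$ at $t=-1$.
\end{proof}

Multiplication by $q_a$ annihilates $a^\pm$. So integrating a vertex against a monomial in the $q_a$ restricts it to a lattice of rank two, where alternating 4-forms vanish. We obtain the rule
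\begin{equation}\label{eq:three}
\int(\text{vertex})(\text{invariant})\equiv0\pmod 3 .
\end{equation}
In particular, a term vanishes modulo 9 if it contains a vertex together with a further factor $[a,b]\cdot[a,b]$, or together with the square of a vertex.

\subsection{The restrictions}

We need two facts about the action of $B_{2g+1}$ on $H$. It maps onto $\mathrm{Sp}(2g,\Z/9)$, by A'Campo~\cite{AC}. The kernel of the map to $\mathrm{Sp}(2g,\F_3)$ is normally generated by $\sigma_1^3$ and $\tau_5$, by Assion~\cite{As}. (In the form given by Wajnryb~\cite{Wa}, the second relator is another element of $B_5$. The two are equivalent, since $B_5$ modulo $\sigma_1^3$ is an extension of $\mathrm{Sp}(4,\F_3)$ by the group of order three generated by $\tau_5$~\cite{Co}.) A \emph{3-move} inserts $\sigma^{\pm3}$ in a band.

\begin{lemma}\label{l:reduce}
A link $L$ with $d(L)=d$ is related by 3-moves to the closure of
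\[
\tau\prod_{d<i\le g}\ep_{2i}\prod_{i\le g}\ep_{2i-1}
\]
on $2g+1$ strands, for some $g$ and some product $\tau$ of powers of double twists. For $\tau=1$ this closure is the unlink of $d+1$ components.
\end{lemma}

\begin{proof}
Write $L$ as a plat, that is, as the closure of $\be\prod\ep_{2i-1}$ with $\be\in B_{2g+1}$. Let $\Lambda\subseteq H/3H$ be spanned by the $u_{2i-1}$. Then $d=\dim(\Lambda\cap\be\Lambda)$, and this number determines the double coset of $\be$ under the stabilizer of $\Lambda$.

The plat is unchanged if we multiply $\be$ on either side by a half twist of one of the $g$ bands, or by a braid carrying one band round another strand. Braids of the second kind induce sign changes and elementary matrices on $\Lambda$, and those of the first kind are transvections along $\Lambda$. Together they generate the stabilizer. So we may assume that $\be$ agrees in $\mathrm{Sp}(2g,\F_3)$ with the braid that shifts the last $g-d$ bands by one place. Now apply Assion's theorem.
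\end{proof}

\begin{theorem}\label{th:nec}
For every link $L$, the polynomial $V(L)$ has property $(D_{d(L)})$. The Jones polynomial of a knot is admissible.
\end{theorem}

\begin{proof}
We show by induction on $d$ that $d(L)\ge d$ implies $(D_d)$. Since $\sigma^3=1-\Phi\ep$, a 3-move changes $V$ by a unit times $\Phi V(L')$ with $d(L')\ge d-1$, and this has $(D_d)$. So we may take $L$ as in Lemma~\ref{l:reduce}. Then $f=V(L)$ has $f_j=0$ for $2j<d$, by Lemma~\ref{l:exp}. If $d=2j>0$ then $3\mid f_j$, because $f(\zeta)$ is divisible by $(\sqrt{-3})^{d}$. This proves $(D_d)$.

Now let $d(L)=4$, and let $\chi(f)\in\F_3$ be the residue of $f_2f(\zeta)/27$ modulo $\sqrt{-3}$. It is unchanged when $f$ is multiplied by a unit. If $d(L')\ge3$ then $V(L')\in\m^3$, by $(D_3)$ and the value at $\zeta$. So 3-moves preserve $\chi$, and we may again use Lemma~\ref{l:reduce}.

Normalize $f$ so that it equals $h^4$ when $\tau=1$. Then $f(\zeta)=9\zeta^2$. The integral in Lemma~\ref{l:exp} reduces to one in $u_2,u_4,u_6,u_8$. It gives $q_{u_2}q_{u_4}q_{u_6}q_{u_8}$ the value $1$, because each of the four corresponding cuts multiplies the polynomial of the unlink by $t/h$. Modulo 3 times invariants we have $\sum n_i\Om_i^2=n\,[u_2,u_4]\cdot[u_6,u_8]$ for some $n$. By \eqref{eq:three}, $f_2\equiv24n^2\pmod9$. Thus $\chi(f)=-n^2\neq1$, which is (A4).
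\end{proof}

\begin{example}
The closure of $\tau_5$ is the torus link $T(5,10)$. Summing over spins gives
\[
f=Q^2+4(Q-2)(t^6-1)+(t^2+1+t^{-2})(t^{16}-1),
\]
so $f(\zeta)=9$ and $f=240h^2+O(h^3)$. Lemma~\ref{l:exp} gives $2\int(\Om^2)^2=2(72+48)=240$ as well. Here $\chi=-1$.
\end{example}

\section{Realization I: approximation near $t=-1$}\label{s:loc}

Call $f\in\cO$ \emph{approximable} if for every $N$ there is a link $L$ such that $V(L)$ is congruent to a unit times $f$ modulo $\m^N$.

\subsection{Lifting a solution}

Insert double twists with exponents $n=(n_1,\dots,n_r)$ in $r$ disjoint boxes of a link diagram, and call the resulting polynomial $V(n)$.

\begin{lemma}\label{l:hensel}
Suppose that an ideal $\fb$ of $\cO$ contains $f-V(0)$ and every $V(n)-V(0)$. Then $n\mapsto V(n)-V(0)$ is a polynomial map $\F_3^r\to\fb/\m\fb$, of degree at most two in each variable. If it takes the value $f-V(0)$ at a point where its derivative is onto, then $f$ is approximable.
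\end{lemma}

\begin{proof}
In one box put $Z=\tau_k-1$ and $I=Z\,\cO[Z]$. The polynomial $V$ is multilinear in fillings of the boxes by elements of $\cO[Z]$, and it lies in $\fb$ if some filling lies in $I$. The eigenvalues of $Z$ show that $Z^3\in hI$. This gives the first assertion. It also shows that a partial derivative is computed by inserting $\partial=Z-Z^2/2$.

We claim that for $a+b\ge1$ there is a tangle which, up to a unit, equals
\begin{equation}\label{eq:step}
1+3^ah^bu\,\partial\quad\text{modulo}\quad h^b(3^{a+1},h)I,\qquad u\in\Z_3^\times .
\end{equation}
We work modulo $\m^N$, so negative powers are available as positive ones. For $b=0$ take $\tau_k^{3^a}$.

For $b\ge1$, close up the tangle $(1,s^j)$ along a meridian of the box. This acts by $1+s^j(C_m^2-1)$, where $C_m=t^m+t^{-m}$. Up to a unit it is $1+\eta_jZ'$, where
\[
Z'=C_m^2-C_1^2,\qquad\eta_j=\frac{s^j}{1+s^j(C_1^2-1)} .
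\]
For $m=2,3$ the ratio $Z'/Z$ equals $t^{-4}(t^2-1)$ and $t^{-6}(t^4-1)/(t^8+1)$. Linear interpolation between these gives $Z'\equiv-2h\,\partial$ modulo $h^2I$. Now take the multiplicative finite difference of order $b-1$ of $1+\eta_jZ'$ with respect to $j$, and compute its logarithm over $\mathbb{Q}_3[[h]]$. The difference of each $\eta_j^{\,l}$ is divisible by $h^{b-1}$. For $l=1$ its leading coefficient is $\pm(y\frac{d}{dy})^{b-1}\frac{y}{1+3y}$ at $y=1$, a 3-adic unit. So we obtain $1+h^bu\,\partial$ modulo $h^{b+1}I$, and its $3^a$-th power gives \eqref{eq:step}.

Start at the given point. Suppose that the error lies in $h^b(3^a,h)\fb$, with $a+b\ge1$. The derivative is onto, so inserting suitable powers of \eqref{eq:step} moves the error into $h^b(3^{a+1},h)\fb$. These insertions do not change the derivative modulo $\m\fb$. Increasing $a$, and then $b$, moves the error into $\m^N$.
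\end{proof}

\subsection{The templates}

Let $\fb_d$ be the ideal of elements which have $(D_d)$ and are divisible by $\Phi h$. By comparing weights, it is minimally generated by
\[
\Phi^{d+1-2k}h^k\quad(1\le k\le d/2),\qquad\text{together with }\ \Phi h^{(d+1)/2}\ \text{ if $d$ is odd}.
\]
We call the latter the \emph{odd generator}. By Theorem~\ref{th:nec}, double twists in a link with $d(L)\ge d$ change $V$ by elements of $\fb_d$.

Consider the closure of $\tau\prod_\al\sigma_\al^{3g_\al}$ on $d+1$ strands, where $\tau$ is a product of double twists with exponents $n_i$. Put
\[
q=\sum g_\al q_\al,\qquad\Theta=\sum n_i\Om_i^2,\qquad\sum_kG_kX^k=\int\exp(-q-2X\Theta).
\]
Then
\begin{equation}\label{eq:model}
V(n)-V(0)\equiv\sum_{1\le k\le d/2}\frac{G_k}{3}\,\Phi^{d+1-2k}h^k
\end{equation}
modulo $\m\fb_d$ and the odd generator. To see this, expand $\sigma_\al^{3g}=1-\Phi\,(g+O(h))\,\ep_\al$. By Lemma~\ref{l:exp}, a term with $r$ cuts contributes a multiple of $\Phi^{r+1}h^k$, where $k=\max(1,\lceil(d-r)/2\rceil)$. This is negligible unless $r=d-2k$, and then the same lemma gives its coefficient.

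Only the data modulo 9 matter in \eqref{eq:model}. The $q_\al$ for arcs joining all pairs of punctures span the quadratic invariants, so $q$ is arbitrary. If $\Om$ and $\Om'$ belong to orthogonal symplectic planes, then A'Campo's theorem lets us include any multiples of $\Om^2$ and of $2\Om\cdot\Om'=(\Om+\Om')^2-\Om^2-\Om'^2$ in $\Theta$.

To reach the odd generator we use a \emph{curl}. Choose four adjacent strands and make a Markov stabilization on the fourth, so that locally there are five. Next to the new crossing insert a power of $\tau_5\tau_3^{-1}$, where $\tau_3$ acts on the first three strands. We may also insert conjugates of it by braids on the strands to the left of the last two. Cutting the band $\al$ formed by the last two strands annuls the insertion. Now expand the new crossing. It shows that the effect of the insertion on $V(L)$ is a unit times its effect on the split union of $L$ and an unknot, which is given by \eqref{eq:model} for $d+1$. The unit changes sign modulo $\m$ when the crossing does. For a curl on the last strand, the contribution to $\Theta$ is
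\[
2\Om\cdot[\al,u]+[\al,u]\cdot[\al,u],\qquad u\equiv\pm u_d\ \text{ modulo }u_1,\dots,u_{d-1},
\]
where $\Om$ belongs to the three strands.

\begin{proposition}\label{p:local}
Every admissible polynomial is approximable.
\end{proposition}

\begin{proof}
Multiply $f$ by a unit so that $f\equiv h^d\pmod\Phi$. The case $d=0$ is trivial. The closure of $(1,1+hg)$ has $V=h+\Phi_3g$, so Lemma~\ref{l:affine} settles $d=1$.

For $d\ge2$ we use the templates above, which have $V(0)\equiv h^d\pmod\Phi$. In each case $q$ will have a free coefficient $g$ for which $\partial G_0/\partial g$ is a unit. The value of $V(0)$ at $t=-1$ is divisible by $3^d$ and is affine in $g$, with slope $3^d$ times a unit. So we can choose $g$, and change $f$ by a multiple of $3^N\Phi$, to make $f-V(0)$ divisible by $\Phi h$. It then lies in $\fb_d$. It remains to check the hypothesis of Lemma~\ref{l:hensel}. In what follows $a_i,b_i$ is a symplectic basis modulo 9, and $\Om_i=[a_i,b_i]$.

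\smallskip
\emph{The case $d=2j\ge6$.} Write $x,y,z,w$ for $a_1,b_1,a_2,b_2$, and take
\begin{align*}
q&=(x,z)+q_y+q_w+gq_{a_3}+q_{b_3}+\sum_{i\ge4}(q_{a_i}+q_{b_i}),\\
\Theta&=\sum_{i<j}\Om_i\cdot\Om_{i+1}+n_1\Om_3^2+n_2\,[x,w]\cdot\Om_3+\sum_{k=3}^jn_k\,\Om_1\cdot\Om_k .
\end{align*}
The $n_2$ term is allowed because $[x,w]=[x,y+w]-[x,y]$. In a non-zero integral each basis vector occurs exactly twice. Hence $G_1/3$ is a unit times $n_1$. By \eqref{eq:three}, $n_1$ does not affect any other $G_k$ modulo 9.

The vertices with coefficients $n_2,\dots,n_j$ contain $x$ but not $z$. If two of them occur in a term, then $z$ can only be supplied by $(\Om_2\cdot\Om_3)^2$, and the term vanishes modulo 9. If just one occurs, then modulo 9 the vertex $\Om_2\cdot\Om_3$ occurs exactly once. For $n_2$ the only surviving term consists of these two vertices, the factor $(x,z)$, and diagonal terms of $q$. For $n_k$ with $k\ge3$, the second $y$ must come from $\Om_1\cdot\Om_2$, and the only surviving term has the cycle of vertices
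\[
(\Om_1\cdot\Om_2)(\Om_2\cdot\Om_3)\cdots(\Om_k\cdot\Om_1).
\]
By \eqref{eq:vertex}, each of these terms integrates to 3 times a unit. So for every $k$, the residue of $G_k/3$ is a constant plus a unit times $n_k$, and Lemma~\ref{l:hensel} applies.

\smallskip
\emph{The case $d=2j+1\ge7$.} Use the same $q$ and $\Theta$ on the first $d$ strands, and add $q_{u_d}$ to $q$. This changes the $G_k$ at most by a sign. Put a curl on the last strand, with one insertion for $\Om_j$ of exponent 1 and one for $\Om_1$ of exponent $n'$. Modulo $\m\fb_d$, only the top generator of $\fb_{d+1}$ survives, and it is the odd generator of $\fb_d$. Its coefficient is an integral of vertices alone. The vector $u_d$ occurs only in the two new vertices, so modulo 9 the only term involving $n'$ is the cycle through $\Om_1,\dots,\Om_j$ and $[\al,u_d]$. Thus $n'$ changes only the coefficient of the odd generator, and it does so linearly with unit slope. The map is triangular, and Lemma~\ref{l:hensel} applies.

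\smallskip
\emph{The case $d=5$.} Take $q=\pm(q_{u_1}-q_{u_5})+q_{u_2}+gq_{u_3}+q_{u_4}$. Use $\tau_3^{n_1}$ on strands 3--5, $\tau_5^{n_2}$ on strands 1--5, and $\tau_5^{n_3}$ on strands 2--6. Then $G_1/3$ is linear with unit slope in $n_1$, and $G_2/3\equiv\pm(n_2^2-n_3^2)$. The sign is at our disposal, and the required value does not depend on it, since $V(0)\in\m^5$. So we can attain that value with $n_2=1$. Add a curl as in the previous case, with $j=2$. The slope in $n'$ is a unit plus a multiple of $n_3$. It is therefore non-zero after replacing $n_3$ by $-n_3$ if necessary.

\smallskip
\emph{The cases $d=2,3$.} For $d=2$ take $q=gq_{u_1}+q_{u_2}$ and $\tau=\tau_3^{n_1}$. For $d=3$ add $q_{u_3}$, and two curls of opposite signs with exponents $n'$ and $n''$. Terms involving both curls lie in $\fb_5\subseteq\m\fb_3$. So the curls contribute $\pm(n'^2-n''^2)\Phi h^2$, and this quadratic form takes every value at a non-singular point.

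\smallskip
\emph{The case $d=4$.} If $\chi(f)=-1$, take $q=q_{a_1}+q_{b_1}+gq_{a_2}+q_{b_2}$ and $\Theta=n_1\Om_2^2+n_2\,\Om_1\cdot\Om_2$. Then $\chi(V(n))=-n_2^2$, as in Theorem~\ref{th:nec}, and Lemma~\ref{l:hensel} applies with $n_2=1$.

By (A4), the only other possibility is $\chi(f)=0$. Then $f\in\m^4$, and we use $\fb=\Phi h\,\m^2$, which contains $\fb_5$. Start from the closure of $\sigma_1^3\sigma_2^{3g}\sigma_3^3\sigma_4^{-3}$. Put $\tau_3^{n_1}$ on strands 2--4, a pair of opposite curls on strands 1--4, and another such pair on strands 2--5. The link is a connected sum, so the cases $d=2,3$ give the separate effects of these three modifications. Modulo $\m\fb$ they are arbitrary multiples of
\[
\Phi h(h^2-\Phi^2),\qquad\Phi h^2(h-\Phi),\qquad\Phi h^2(h+\Phi),
\]
attained at non-singular points, and these three elements generate $\fb$.

We must check the remaining terms. The element $\tau_3-1$ is $\Phi h$ times a combination of diagrams with at most two cuts. So its effect lies in $\fb$, and its joint effect with a curl lies in $\Phi h\,\fb_3\subseteq\m\fb$. The joint effect of two curls is given by \eqref{eq:model} for $d=6$. There $G_3\equiv0\pmod9$, since each new vector $\al$ must be supplied by $[\al,u]\cdot[\al,u]$ or by the square of a vertex. So this effect lies in $\m\fb$. The joint effect of three or more curls lies in $\fb_7\subseteq\m\fb$.
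\end{proof}

\subsection{Fixing the determinant}

\begin{lemma}\label{l:det}
Let $f$ be admissible and $N\ge1$. There is a knot $K$ with $V_K(-1)=f(-1)$ such that $V_K$ is congruent to a unit times $f$ modulo $(p,h)^N$ for every prime $p$ dividing $f(-1)$.
\end{lemma}

\begin{proof}
We first make a general claim. Let $M$ be odd, and let $L$ have non-zero determinant. Then we can change $L$, multiplying $V$ by a unit modulo $(M,h)^N$, so that only primes dividing $M$ divide its determinant.

Take $N'$ large, and let $a,b$ be coprime integers with $M^{N'}\mid b$. There is a rational tangle $a(t)+b(t)\ep$ whose value at $t=-1$ is $a+b\ep$. If $3\mid b$, it is related to the identity by 3-moves, so $\Phi\mid b(t)$. Lemma~\ref{l:affine} gives $1+hg\in Y$ with $g$ close to $b(t)/a(t)$. After multiplying by $s^{g(-1)}$ we may assume that $g(-1)=0$. The product of the rational tangle with $(1,1+hg)$ is then a unit times the identity modulo $(M,h)^N$, and it still equals $a+b\ep$ at $t=-1$.

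Insert such a tangle in each band of a spanning surface for $L$ made of one disc and some bands. The determinant is a multilinear form in the pairs $(a,b)$. Its content is 1, since cutting all the bands gives the unknot. We choose the pairs in turn, so that the content of the remaining form $aF_0+bF_1$ involves only primes dividing $M$. Note that $F_0\ne0$, as $N'$ is large. If $F_0,F_1$ are independent, take $a=1$. Then $b$ need only avoid one residue at each of finitely many primes not dividing $M$. Otherwise $F_0=uF$ and $F_1=vF$ with $u,v$ coprime. Write $u=u_1u_2$, where $u_2$ is the largest factor prime to $M$. Solve $u_2a+vM^{N'}b'=1$ and put $b=u_1M^{N'}b'$. This proves the claim.

If $3\mid f(-1)$, apply the claim with $M=3$ to a link given by Proposition~\ref{p:local}. Otherwise start with the unknot. Take the connected sum with the closure of $(1,s(1+hg))$, whose polynomial is $t+\Phi_3g$. By Lemma~\ref{l:affine} we can make this a unit at $\m$, and close to $f$ at $(p,h)$ for each prime $p\ge5$ dividing $f(-1)$. Now apply the claim with $M=|f(-1)|$. For large $N$ the determinant becomes $|f(-1)|$. This is odd, so the link is a knot. Finally, (A1) gives $V_K(-1)\equiv f(-1)\equiv1\pmod4$, so the signs agree.
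\end{proof}

\section{Realization II: exact addition}\label{s:glob}

The aim of this section is to realize $1+aX$ exactly, whenever $X^2=0$ in a Temperley--Lieb algebra and $a$ is divisible by a high power of $c$. We treat one prime at a time. Throughout, $\p$ is a prime ideal of $R$ with $c\notin\p$. A vector is \emph{null} if all of its closures vanish modulo $\p$. A tensor product of non-null vectors is non-null. In $S_2$ and $S_3$ the Gram determinants divide a power of $c$, so there a vector is null only if it is zero modulo $\p$.

\subsection{Modifying a template}

To \emph{push} a band is to carry it, as a flat ribbon, round a loop among the other strands. The resulting braid acts trivially when the band is cut, at either end.

Let $D$ push one band round a second. It is trivial when either is cut. When both carry $P$, its eigenvalues are $t^{4},t^{2},t^{-2}$ or their inverses, and these differ from 1 modulo $\p$. So when the first band carries $P$, \emph{cutting the second band is a linear combination of powers of $D$}.

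\begin{lemma}\label{l:control}
Let $T_0$ be a tangle inducing a map $S_n\to S_{n'}$ which is onto modulo $\p$. Let $\cS$ be a non-empty set of disjoint bands at its input. Let $\psi$ be a vector which is non-null after $P$ is applied to each band of $\cS$. Consider the tangles $T$ which agree with $T_0$ on every vector in which some band of $\cS$ is cut. Then the vectors $(T-T_0)\psi$ span $S_{n'}$ modulo $\p$.
\end{lemma}

\begin{proof}
We may assume that $P$ has already been applied. Let $U$ denote the addition of auxiliary cups on the right. We construct a braid $g$ with two properties. First, $gU=U$ whenever a band of $\cS$ is cut. Second, $\xi=P_fgU\psi$ is non-null, where $f$ is the last auxiliary band.

For the first band of $\cS$, let $g$ push it round one strand of $f$. This produces a plain hook. Its coordinate $B$ is a unit modulo $\p$, and the trivalent vertex with three legs $P$ has a left inverse, since its bubble is $(Q-2)/\delta$. So $\xi$ is non-null.

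Suppose that $g$ and $f$ have been found for some of the bands, with $g$ passing over the others, and let $j$ be the next band. Add a cup $f'$. Let $x$ push $f$ round one strand of $f'$, let $D$ push $j$ round $f'$, and put
\[
g'=g^{-1}\,x^{-1}D^mx\,g .
\]
If $j$ is cut then $D$ disappears. If an earlier band is cut then $f$ stays cut, so $x$ disappears and $D$ acts on a cut band. In both cases $g'U=U$. A linear combination of the $D^m$ cuts $f'$. It produces the coordinate $E$ of one hook \eqref{eq:hook} times the coordinate $B$ of another, with $n=\pm1$, and both are units modulo $\p$. So $P_{f'}g'U\psi$ is non-null for some $m$. This completes the construction of $g$.

After $gU$, put a zigzag in the strand to the left of $f$, and replace its cap by two nested caps which join its two strands to those of $f$. Absorb the other auxiliary bands into a strand by zigzags, and apply $T_0$. Just before the caps, insert any product $Z$ of pushes and twists of $f$. The resulting tangle $T_Z$ agrees with $T_0$ when a band of $\cS$ is cut.

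Write $\varphi$ for the part of $T_Z$ after $Z$. Adding a half twist of $f$ changes $T_Z\psi$ by a unit times $\varphi Z\xi$. Linear combinations of the $Z$ cut any two adjacent strands outside $f$. They therefore act on $\xi$ as the whole Temperley--Lieb algebra of those strands. Because of the nested caps, a suitable crossingless diagram closes $\xi$ in any prescribed way and feeds any prescribed matching to the rest of $\varphi$. Since $\xi$ is non-null and $T_0$ is onto, the vectors $\varphi Z\xi$ span.
\end{proof}

\begin{lemma}\label{l:gates}
There are constants in $R[c^{-1}]$, of which $\mu,\mu',\al_1,\dots,\al_4,\be,\be_3$ are non-zero modulo $\p$, such that the following hold.
\begin{enumerate}
\item If $x,x'\in\cX$, then $\mu xx'\in\cX$.
\item For every hook, $\mu'B\in\cX$. For every normal triple, $\al_4E+\be_4B\in\cX$.
\item From a hook and $x\in\cX$ we can make a normal triple with
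\[E'=\al_3E+\al'B+\al''Bx,\qquad B'=\be_3Bx.\]
\item From two normal triples we can make a normal triple with
\[E'=\al_1E_1B_2+\al_2B_1E_2+\al_0B_1B_2,\qquad B'=\be B_1B_2 .\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each input becomes a fixed crossingless diagram after one cap. For $x\in\cX$ the input is $1+xP$, capped at the top. Let $T_0$ be the crossingless template which applies these caps and absorbs what is left into a strand of the output. The output is the identity in (i) and (ii), and three cups in (iii) and (iv).

Regard the output points as further inputs, so that $n'=0$. We apply Lemma~\ref{l:control} with $\psi$ a tensor product of one vector for each input and the covector which reads the output coordinate that we want. We always put the top band of the output in $\cS$ in (i) and (ii), and its points $2,3$ in (iii) and (iv). The output then has $\la_0=1$, or is normal. To \emph{test $x$} means to put the two left-hand points of $1+xP$ in $\cS$, which makes $T-T_0$ proportional to $x$. The factors of $\psi$ remain non-null after these projections. Indeed, by the zigzag identity, a non-zero vector killed by one cap cannot have a cup in an overlapping position.

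For (i), test $x$ and $x'$. For (ii), put all three ports of the hook in $\cS$, or ports 1 and 2 of the normal triple.

For (iv) we apply the lemma three times. Each new template is non-null, since it agrees with $T_0$ after a cut. First remove the cup at port 3 of the output, and put all input ports in $\cS$ except port 3 of the first input. This adds multiples of $E_1B_2$ and $B_1B_2$ to $E'$, and we can make the first non-zero modulo $\p$. Next do the same with the inputs exchanged. Restore the cup, so that $B'$ is still zero. Finally put all six ports in $\cS$, and make the coefficient of $B_1B_2$ in $B'$ non-zero.

For (iii), first omit the input $x$ and the cup at port 3 of the output, and use ports 1 and 2 of the hook. Then restore both, use all three ports, and test $x$.
\end{proof}

There is no term $E_1E_2$ in (iv). So the ratio $W=E/B$ of the output is an affine function of the ratios of the inputs, and this is our addition.

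We record two consequences of (i). Taking $x=x'=s-1$ shows that $\mu h\in R$. By \eqref{eq:amp}, $x_1=(t^6-1)\rho_2$ lies in $\cX\setminus\p$, and $\mu x_1$ is divisible by $c$ in $R$. Also, $\cX\setminus\p$ contains both
\[
x_0=\mu^2(s-1)^2(s^{-2}-1)\qquad\text{and}\qquad-x_0=\mu^2(s^{-1}-1)^2(s^2-1).
\]

\subsection{Short sums}

\begin{lemma}\label{l:short}
Let $\cM\subseteq R[1/D]$ be a multiplicative monoid containing $-1$, $t^{\pm1}$ and $1/D$. Suppose that at each point of the unit circle some element of $\cM$ has a pole or has modulus greater than 1. Let $\ell(x)$ be the least number of elements of $\cM$ with sum $x$. Then $\ell(x^m)\le e^{o(m)}$ for every $x\in R[1/D]$.
\end{lemma}

\begin{proof}
By compactness, and by taking powers, choose $g_1,\dots,g_r\in\cM$ with $\max|g_i|>4r$ on the circle. Put
\[
u_i=g_i(t^{-1})\Big/\sum_lg_l(t)g_l(t^{-1}).
\]
Then $\sum u_ig_i=1$, and $|u_i|\le1/(4r)$ on the circle. Write $\|\cdot\|$ for the sum of the moduli of the Fourier coefficients. The spectral radius formula in the Wiener algebra gives $\|u_i^j\|=O((2r)^{-j})$. Expanding a high power of $\sum u_ig_i$ therefore gives
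\[
1=\sum_wu_wg_w,\qquad g_w\in\cM,\qquad\sum_w\|u_w\|<\tfrac12 .
\]
For a large integer $K$, choose $p_w\in R$ with $\|p_w-Ku_w\|=o(K)$. Then $K-\sum p_wg_w=v/D^k$, where $k$ is fixed, $v\in R$ and $\|v\|=o(K)$. Hence $L=\ell(K)<K$ for some $K$.

Let $\theta=\limsup_n\log\ell(n)/\log n$, which is at most 1. The multinomial expansion of $K^m$ has at most $(m+1)^L$ terms, with coefficients at most $L^m$. So $\ell(K^m)\le L^{\theta m}e^{o(m)}$. Writing integers in base $K$ gives $\theta\log K\le\theta\log L$, and so $\theta=0$. The multinomial expansion of $x^m$ now gives the result.
\end{proof}

Take a two-string tangle whose strings run from top to bottom, replace each string by a flat band, and attach the result to ports 1 and 2 of a hook. We obtain another hook. Its $E$ and $B$ are multiplied by the eigenvalues $\Lambda_0$ and $\Lambda_1$ of the doubled tangle on the parts of $P\otimes P$ of spin 0 and spin 1.

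\begin{definition}
The \emph{gains} for $\p$ are the functions $1/y$ with $y\in Y\setminus\p$, the ratios $\Lambda_0/\Lambda_1$ with $\Lambda_1\notin\p$, and the functions $1/(\mu x)$ with $x\in\cX\setminus\p$. The prime $\p$ is \emph{good} if at each point of the unit circle some gain has a pole or has modulus greater than 1.
\end{definition}

\begin{lemma}\label{l:ratio}
If $\p$ is good, then every element of $R_\p$ is the ratio $E/B$ of a normal triple with $B\notin\p$.
\end{lemma}

\begin{proof}
Pass the hook with $E=1$ and $B=0$ through part (iii) of Lemma~\ref{l:gates}, then through each input of (iv), and then through (ii). For the other inputs use a triple whose $B$ is a multiple of $\be\be_3$ outside $\p$. This gives an element of $\cX\setminus\p$ divisible by $\al_1\al_2\al_3\al_4\be\be_3$. Choose finitely many gains which show that $\p$ is good. By (ii), their denominators also divide elements of $\cX\setminus\p$. Using (i) and $x_1$, we find a gain $1/D$ such that $R[1/D]$ contains $c^{-1}$, the chosen gains, and the inverses of $\mu$ and of the constants just listed. Let $\cM$ be generated by $-1$, $s^{\pm1}$, $1/D$ and the chosen gains.

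An element of $\cM$ has the form $M=\pm g/x'$. Here $g$ is a factor by which we can multiply the ratio of the plain hook, and $x'$ is a product of factors $\mu x$. Thus both $\pm x_0x'$ lie in $\cX$. Apply (iii) twice, once with the factor $sg$ and the input $\pm x_0x'$, and once with $g$ and $\mp x_0x'$. The two resulting ratios have sum $CM+C'$, where $C,C'\in R[1/D]$ do not depend on $M$, and $C$ is a unit.

Compose three copies of (iv) in a tree of depth two, and fix its two outer inputs. This gives the operation $\gamma(W_1+W_2)+\gamma'$ on ratios, where $\gamma=\al_1\al_2/\be^2$. A tree of these operations with $2^m$ pairs of leaves has ratio
\[
\gamma^{m+1}\Bigl(C\sum_{i=1}^{2^m}M_i+2^mC'\Bigr)+\gamma'\sum_{j=0}^m(2\gamma)^j .
\]
For this to equal a given $W\in R[1/D]$, the sum of the $M_i$ must equal a certain sum of $O(m)$ terms $C''2^i\gamma^{-j}$. Here $0\le i,j\le m+1$, and $C''$ takes boundedly many values. By Lemma~\ref{l:short}, $e^{o(m)}$ elements of $\cM$ suffice. Now $0=1-1$ is a sum of two elements of $\cM$. Also $0=D\cdot(1/D)-1$ is a sum of an odd number of them, because $D(1)=0$. So for large $m$ we can use exactly $2^m$ elements.

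Finally, let $W\in R_\p$ have denominator $D'\notin\p$. Realize $(D'-\be_4)/\al_4$ and apply (ii). This gives $BD'\in\cX\setminus\p$. We may therefore enlarge $D$ so that $W\in R[1/D]$.
\end{proof}

\begin{lemma}\label{l:sqzero}
Let $\p$ be good, and let $X$ be an element of a Temperley--Lieb algebra over $R$ with $X^2=0$. Then there is $a\in R\setminus\p$ such that $1+raX$ is realizable for all $r\in R$.
\end{lemma}

\begin{proof}
Let the algebra have rank $k$. Take as inputs $k$ normal triples, an element $x\in\cX$, and the identity of the algebra. Let $T_0$ absorb the triples and $x$, and pass the last input to the output. Apply Lemma~\ref{l:control} $k$ times. At the $i$-th step, test $x$ and put every port in $\cS$ except port 3 of the $i$-th triple. Each template is onto, since it agrees with $T_0$ after a cut. The final output is
\[
1+xB_1\cdots B_k\Bigl(N_0+\sum_iW_iN_i\Bigr),
\]
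and we can choose $N_1,\dots,N_k$ to be a basis modulo $\p$. By Lemma~\ref{l:ratio} we can make the expression in parentheses equal to $X$, with every $B_i\notin\p$.

Apply (ii) to the plain hook with $(1,s^j)$ inserted, and use (i) to multiply by $\pm x_0$. So $x$ may be any $\pm s^jx'$, for a fixed $x'\notin\p$. Since $X^2=0$, composing these tangles adds their coefficients.
\end{proof}

\subsection{Finding the gains}

\begin{lemma}\label{l:good}
Every prime $\p$ with $c\notin\p$ is good.
\end{lemma}

\begin{proof}
At the zeros of $c$, the gain $1/(\mu x_1)$ has a pole. Let $z$ be any other point of the circle. It is enough to find
\begin{equation}\label{eq:small}
y\in Y\quad\text{with}\quad0<|y(z)|<1 .
\end{equation}
If $y\notin\p$ this is clear. If $y\in\p$, apply Lemma~\ref{l:gates}(ii) for the prime of polynomials vanishing at $z$. It gives $1-\mu't\kappa s^jy^m\in Y\setminus\p$. This has modulus less than 1 at $z$ for large $m$ and suitable $j$, because the powers of $-z$ lie in no half-plane bounded by a line through $0$.

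From now on we evaluate at $t=z$. By \eqref{eq:amp}, $Y$ contains
\[
y=1-(1-u)(1-\la)\nu,\qquad u\in\langle s\rangle,\quad\la\in\langle t^3\rangle .
\]
For $\la=t^3$ this is $t\Phi+\rho_1u$. It equals $1$ at $u=1$ and $t^4$ at $u=s$. So $|y|<1$ on one of the two open arcs between $1$ and $s$. Both arcs contain powers of $s$, unless $s=e^{\pm2\pi i/N}$. Moreover $y=0$ forces $|\Phi|=|\rho_1|$, which happens only when $s$ has order 7, and in that case $y\equiv1\pmod{1-s}$ is non-zero.

By conjugation we are left with $s=e^{i\phi}$, where $\phi=2\pi/N$ and $N=5$ or $N\ge7$. For $N\ge7$, take $u=s^{-1}$ and $\la=e^{i\be}$ with $0<\be<\pi$. Then
\[
y=1-4\nu\sin\tfrac\phi2\sin\tfrac\be2\;e^{i(\be-\phi)/2},\qquad(2\nu-1)\tan\tfrac\phi2=\tan\tfrac{3\phi}2 .
\]
So $|y|<1$ exactly when $\be<\pi-3\phi$, and $y=0$ is possible only for $N=10$. Since $t^{-3}=e^{i(\pi-3\phi)}$, a suitable $\la$ exists unless $\pi-3\phi$ divides $2\pi$. This leaves $N=5,7,8,9,10,12,18$.

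For $N=5$ we have $\rho_1=-s^4$. The maps $y\mapsto sy$ and $y\mapsto1+\rho_1(y-1)$ are then rotations of finite order about different points, and the first has order five. By the crystallographic restriction their orbits are dense, which gives \eqref{eq:small}.

Tying a band in a zero-framed knot gives $J_3\in Y$, where $J_n$ is the normalized $n$-dimensional coloured Jones polynomial of the knot. For $N=18$, the figure-eight knot has
\[
J_3=1+(2\cos\phi-2\cos3\phi)(1-2\cos2\phi-2\cos3\phi)=-0.347\ldots
\]
By Morton's formula~\cite{Mo}, passing to the $(p,q)$-cable replaces $J_3$ by
\[
\frac{t^{-2pq}}{[3]}\Bigl(1+t^{q(p+1)}[2p+1]J_{2p+1}-t^{q(p-1)}[2p-1]J_{2p-1}\Bigr).
\]
For $N=10$ we have $t^5=1$, and $p=2$ gives the maps $y\mapsto t^{-4q}(1/[3]-t^qy)$. For $q=1$ and $q=5$ these are rotations of orders ten and two about different points, so again the orbits are dense.

For $N=8,12$, the order of $t$ is $N$, and $J_{N-n}=J_n$ by Habiro's expansion~\cite{Ha}. Taking $p=N/2-1$ and $q$ even gives the maps $y\mapsto2t^{2q}/[3]-y$. Their composites include $y\mapsto2k/[3]-y$ for all $k\equiv1\pmod{N/4}$. Using one connected sum, we reach the value $2k/[3]-(2/[3]-1)^2$. For $N=8$ and $k=-7$ this is $2\sqrt2-3$. For $N=12$ and $k=-5$ it is $\sqrt3-2$.

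For $N=7,9$ we first show that the prime $\p_z$ of polynomials vanishing at $z$ is good. Let $\pi_0,\pi_1,\pi_2$ be the spin projections of $P\otimes P$, and put $\vartheta=Q-1=1-2\cos\phi$. The doubled crossing is proportional to $\pi_0-t\pi_1+t^3\pi_2$, so its $N$-th power is proportional to $2\pi_0+2\pi_1-1$. After a quarter turn, the operators $\pi_0$, $\pi_1$ and $1$ have eigenvalues $(1/\vartheta,1/\vartheta)$, $(1,\frac{\vartheta-2}{\vartheta-1})$ and $(\vartheta,0)$ on spins 0 and 1. So $N$ doubled crossings, turned sideways, have
\[
(\Lambda_0,\Lambda_1)\ \propto\ \Bigl(\frac2\vartheta+2-\vartheta,\ \ \frac2\vartheta+2\,\frac{\vartheta-2}{\vartheta-1}\Bigr).
\]
This is $(-5.85\ldots,-4.49\ldots)$ for $N=7$, and $(-1.22\ldots,-0.45\ldots)$ for $N=9$. It supplies a gain for $\p_z$ at $z$ and $\bar z$. At the two points belonging to the other value $N'\in\{7,9\}$, the gain $1/(\mu(s^{N'}-1))$ has a pole. All remaining points have been treated above, so $\p_z$ is good.

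Now apply Lemma~\ref{l:sqzero} to $\p_z$. Take $X$ to be a multiple of the operator on four strands which reads $\la_0$ and returns $P$. We find that $Y\supseteq1+aR$ with $a(z)\ne0$. Since $\Z[z]$ is dense in $\mathbb{C}$, this gives \eqref{eq:small}.
\end{proof}

For fixed $X$, the elements $a$ such that $1+raX$ is realizable for all $r\in R$ form an ideal. By Lemmas~\ref{l:sqzero} and~\ref{l:good}, every prime containing this ideal contains $c$. We have proved the following.

\begin{theorem}\label{th:add}
Let $X$ be an element of a Temperley--Lieb algebra over $R$ with $X^2=0$. There is an integer $k$ such that $1+aX$ is realizable for every $a\in c^kR$.\hfill$\Box$
\end{theorem}

\section{The application to knots}\label{s:knots}

We begin by adding multiples of $c^k$ to the Jones polynomial of a knot. It is important that $k$ does not depend on the complexity of the knot.

\begin{lemma}\label{l:sat}
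For each $r$ there is $k\ge2$ with the following property. Let $K$ bound a surface made of discs and bands, with at most $r$ of the bands distinguished. For a non-empty set $S$ of distinguished bands, let $K_S$ be the link obtained by cutting them. If $c$ and the $V(K_S)$ generate the unit ideal, then every element of $V_K+c^kR$ is the Jones polynomial of a knot.
\end{lemma}

\begin{proof}
Gather the distinguished bands into a ball, where they form a crossingless matching $v$. Let $v_S$ be the matching with the bands of $S$ cut. Let $\varphi$ be the covector which reads $\la_1$ on each band, so that $\varphi(v)=1$ and $\varphi(v_S)=0$. Any two of the operators $v_S\varphi$ have product zero, and their denominators divide a power of $c$. By Theorem~\ref{th:add}, $v+\sum a_Sv_S$ is realizable for all $a_S\in c^kR$, where $k$ depends only on $r$.

Now do the same in a larger ball containing all the bands. The new covector kills the terms already added, and cutting every band gives an unlink. So we can also add any element of $c^{k'}R$ to $V_K$, for some $k'$. By hypothesis, $c^{k'}$ and the $c^kV(K_S)$ generate an ideal containing $c^k$.
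\end{proof}

\begin{lemma}\label{l:unit}
For each $k$, every element of $1+\kappa cR$ is congruent modulo $c^k$ to the Jones polynomial of a knot.
\end{lemma}

\begin{proof}
Insert $(1,1+x)$ in port 3 of the plain hook, and then undo the full twist. The twist fixes $E+(Q-2)B$ and multiplies $E-B$ by $t^3$. So the result is a hook with $B=-t^{-1}\kappa\Phi x$. We call it the \emph{$x$-hook}.

Arrange $j\ge2$ plain hooks or $x$-hooks in a circle. Join port 3 of each to port 2 of the next, and join every port 1 to a central disc. For these hooks, equal colours across port 1 or port 2 force all three colours to agree, and this propagates round the circle. So only the constant colourings and the proper colourings of a wheel contribute. After inserting $(1,s^i)$ in one band we obtain
\begin{equation}\label{eq:wheel}
V=1+s^iF_j\,B_1\cdots B_j,\qquad F_j=(Q-2)^j+(-1)^j(Q-2).
\end{equation}
Since $\kappa^2$ divides $V-1$, this is the Jones polynomial of a knot. We work modulo $c^k$, where $\kappa c$ is nilpotent, and divide the given element by products of these polynomials until it becomes 1.

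Take $j=2$, with one plain hook and one $x$-hook, where $x=(s^{\pm1}-1)\rho_2^{K}$. This gives every $1\pm s^i\kappa c\,\rho_2^K$. By induction on $K$ we reduce to an element congruent to 1 modulo $\kappa c\,\rho_2^K$, with $K$ as large as we like.

Suppose that the element is congruent to 1 modulo $\kappa c\,\rho_2^K\Phi_3^l$. Take $j>l+1$ with $j-1$ a power of 2. Use one hook as above with exponent $K'$, then $l$ hooks with $x=t^6-1$, and let the rest be plain. At $Q=1$ we have $F_j/(Q-1)=\pm(j-1)$. So \eqref{eq:wheel} gives $1\pm s^i\kappa c\,\rho_2^{K'}\Phi_3^l\,w$, where $w(\zeta^2)$ divides a power of 6. It therefore divides $\rho_2(\zeta^2)^a$, for some $a$ depending only on $l$. With $K'=K-a$ we reduce to an element congruent to 1 modulo $\kappa c\,\rho_2^{K'}\Phi_3^{l+1}$. Since $c=-\rho_2\Phi_3$, the process ends after $k$ steps, provided that $K$ was large enough at the start.
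\end{proof}

\begin{theorem}\label{th:main}
A Laurent polynomial $f\in\Z[t^{\pm1}]$ is the Jones polynomial of a knot in $S^3$ if and only if it satisfies \textup{(A1)--(A4)}.
\end{theorem}

\begin{proof}
Necessity is Theorem~\ref{th:nec}. Let $f$ be admissible. Let $r-1$ be the number of prime factors of $f(-1)$, counted with multiplicity, and take $k$ from Lemma~\ref{l:sat}. Choose $N$ large in terms of $f$ and $k$, and take $K$ from Lemma~\ref{l:det}.

We claim that $\kappa c$ divides $f-V_K$. It is divisible by $\kappa^2\Phi_3$ by (A1), and by $h$ by construction. Its value at $i$ lies in $\{0,\pm2\}$ and is divisible by $(1+i)^3$, so it vanishes. If $3\nmid f(-1)$, then $f(\zeta)$ and $V_K(\zeta)$ are signs which agree modulo $\sqrt{-3}$. If $3\mid f(-1)$, then evaluation at $-1$ shows that the unit in Lemma~\ref{l:det} is 1 modulo $\m$. In both cases $f(\zeta)=V_K(\zeta)$, which proves the claim.

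Next we find $u\in1+\kappa cR$ with $uV_K\equiv f\pmod{c^k}$. This is a linear condition, so it may be checked at each maximal ideal. It is clear unless the ideal contains both $c$ and $V_K$. By (A1) and (A2), such an ideal is $(p,h)$ with $p\mid f(-1)$. There the ideal $(f,c^k)$ has finite colength, so for large $N$ it equals $(V_K,c^k)$. Thus $f\equiv uV_K\pmod{c^k}$ locally, for some $u$. The polynomials $f$ and $V_K$ agree and are non-zero at $-1$ and at $\zeta$. So $u-1$ is divisible by $h\Phi$, which is locally a unit times $\kappa c$.

By Lemma~\ref{l:unit} there is a knot $C$ with $V_C\equiv u$, so that $V_{K\#C}\equiv f\pmod{c^k}$. It remains to apply Lemma~\ref{l:sat} to $K\#C$. Span $K$ by a disc with bands, and consider its Gordon--Litherland form~\cite{GL}. Its corank modulo $p$ is at most the exponent of $p$ in $f(-1)$. A symmetric matrix has a non-singular principal submatrix of size equal to its rank. So cutting at most that many bands gives a link with determinant prime to $p$. Distinguish these bands for each $p$, together with one trivial band leading to an extra disc. There are at most $r$ of them.

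Cutting the trivial band gives $hV_KV_C$. For a maximal ideal which contains $c$ but not $h$, this lies outside the ideal. To cover the ideals $(p,h)$ with $p\nmid f(-1)$ as well, note that the proof of Lemma~\ref{l:sat} adds all multiples of $c^khV_KV_C$. So if we increase $k$ by one at the outset, we may count $V_KV_C$ itself among the generators. Since $V_C\equiv1\pmod c$, no maximal ideal then contains $c$ and all the generators. Hence $f$ is the Jones polynomial of a knot.
\end{proof}

\begin{example}
Let $v=t+t^3-t^4$ be the Jones polynomial of a trefoil. For every integer $n$, the polynomials
\[
v^3+n\kappa c\qquad\text{and}\qquad v^4+n\kappa ch
\]
satisfy the classical conditions (A1) and (A2). We have $\kappa c=24h+O(h^2)$. So by (A3), the first is the Jones polynomial of a knot if and only if $n\equiv0\pmod3$. By (A4), the second is the Jones polynomial of a knot if and only if $n\not\equiv2\pmod3$.
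\end{example}

\begin{remark}
Theorem~\ref{th:main} decides whether a polynomial is realized by a few evaluations and divisibility tests. The knots that the proof produces are very large, and we obtain no useful bound on their crossing numbers.
\end{remark}

\end{document}
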